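\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\def\R{{\mathbb{R}}}
\def\C{{\mathbb{C}}}
\def\H{{\mathbb{H}}}
\def\T{{\mathbf{T}}}
\def\ep{\epsilon}
\def\al{\alpha}
\def\ga{\gamma}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Nonuniqueness in $H^1$]{Semilinear Schr\"{o}dinger flows on Euclidean spaces: nonuniqueness in $H^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two nonuniqueness theorems in the energy space for the defocusing equations
\begin{equation*}
(i\partial_t+\Delta)u=u|u|^{2\sigma}\quad\text{ on }\R^d.
\end{equation*}
For $d\geq 2$ and every $\sigma\in(1/d,2/d)$, each element of a dense subset of $H^1$ is the scattering state of uncountably many global $H^1$ solutions. Thus the wave operator is not single-valued in this range, in contrast with hyperbolic spaces. For $d\geq 3$ and every integer $\sigma>2/(d-2)$, each element of a dense subset of the energy space is the initial value of uncountably many solutions, all of which are continuous in the energy space and conserve mass and energy. Both results come from a linearly unstable self-similar solution, whose instability we derive from the transverse instability of a dark soliton.
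\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{Intro}

The subject of this paper is the defocusing Schr\"{o}dinger equation
\begin{equation}\label{eq1}
(i\partial_t+\Delta)u=N(u),\qquad N(u)=u|u|^{2\sigma},
\end{equation}
on $\R^d$, $d\geq 2$. With $q=2\sigma+2$, its formally conserved quantities are
\begin{equation}\label{conserve}
E^0(u)=\|u\|_{L^2},\qquad E^1(u)=\frac12\|\nabla u\|_{L^2}^2+\frac1q\|u\|_{L^q}^q,
\end{equation}
and the energy space is $\mathcal{E}=H^1\cap L^q$. This is $H^1$ unless $d\geq 3$ and $\sigma>2/(d-2)$. Let $W(t)=e^{it\Delta}$. A global solution has scattering state $u_+$ if
\begin{equation}\label{scat}
\lim_{t\to\infty}\|u(t)-W(t)u_+\|_{H^1}=0.
\end{equation}
We ask whether a finite energy solution is determined by its scattering state, and whether it is determined by its initial value.

Between the mass-critical exponent $2/d$ and the energy-critical exponent $2/(d-2)$ both answers are positive. Solutions in $C(\R:H^1)$ are unique \cite{Caz} and have finite global Strichartz norms \cite{GiVe2,Na1,CKSTT,RV,V,Do1,Do2}, so distinct solutions have distinct scattering states. Ionescu and Staffilani \cite{IoSt} discovered that on the hyperbolic spaces $\H^d$ the same is true for all $\sigma\in(0,2/(d-2))$, however small. The upper endpoint on $\H^d$ was added in \cite{IPS,ZZZ}. On $\R^d$ scattering fails for $\sigma\leq 1/d$ \cite{Bar}. As stressed in \cite{IoSt}, this leaves a range of exponents between $1/d$ and $2/d$ in which even the wave operator $u_+\mapsto u(0)$ is not understood in $H^1$.

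In this range, Nakanishi \cite{Na2} showed by compactness that for $d\geq 3$ every $u_+\in H^1$ is the scattering state of at least one solution; see \cite{HoTz} for $d=2$. The method says nothing about uniqueness. Uniqueness in auxiliary classes was obtained for randomized scattering states and suitable $\sigma$ \cite{Mu,NaYa}. Data in weighted spaces are known to scatter \cite{TsYa,BGTV}. On the negative side, Lee \cite{Lee} showed that the wave operator has limited regularity in $L^2$.

For $\sigma>2/(d-2)$, Ginibre and Velo \cite{GiVe1} constructed global weak solutions for all data in $\mathcal{E}$. Their uniqueness is a long-standing question. Struwe \cite{Stru} proved uniqueness in the presence of a sufficiently regular solution. The known negative results concern norm inflation and loss of regularity \cite{CCT,AlCa}, and blow-up \cite{MRRS,BCGS}. The nonunique generalized solutions of Christ \cite{Chr} lie far outside the energy space.

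We answer both questions in the negative.

\begin{theorem}\label{Main1}
(a) (Scattering states) Let $d\geq 2$ and $\sigma\in(1/d,2/d)$. There is a dense subset $\mathcal{A}$ of $H^1(\R^d)$ such that, for every $u_+\in\mathcal{A}$, uncountably many solutions $u\in C(\R:H^1)$ of \eqref{eq1} satisfy \eqref{scat}.

(b) (Initial data) Let $d\geq 3$ and let $\sigma>2/(d-2)$ be an integer. There is a dense subset $\mathcal{B}$ of $\mathcal{E}$, consisting of compactly supported functions that are smooth away from the origin, with the following property. For every $\phi\in\mathcal{B}$ there are $T>0$ and uncountably many solutions $u\in C([0,T]:\mathcal{E})$ of \eqref{eq1} with $u(0)=\phi$. All of them conserve the quantities \eqref{conserve} on $[0,T]$.
\end{theorem}

We know of no earlier example of nonuniqueness for either problem.

\begin{remark}
By part (a), the wave operator is multivalued at some point of every open subset of $H^1(\R^d)$, in particular at arbitrarily small states. So the one-to-one correspondence between solutions and scattering states that \cite{IoSt} yields on $\H^d$ has no Euclidean counterpart for any $\sigma<2/d$. We do not decide whether every $H^1$ solution scatters when $\sigma\in(1/d,2/d)$.
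\end{remark}

\begin{remark}
Part (b) covers the septic equation for $d\geq 3$, the quintic equation for $d\geq 4$, and the cubic equation for $d\geq 5$. By \cite{GiVe1}, our solutions can be continued as global weak solutions. Neither strong continuity nor exact conservation of energy selects one of them. The assumption that $\sigma$ is an integer serves to make $N$ a polynomial. We do not treat other supercritical exponents, or the analogue of (b) on $\H^d$.
\end{remark}

The overall strategy is the one proposed by Jia and \v{S}ver\'{a}k \cite{JiSv} for the Navier--Stokes equations: find an unstable self-similar solution, then localize it and its unstable manifold. It was carried out with an external force by Vishik \cite{Vi} and Albritton--Bru\'{e}--Colombo \cite{ABC}, with computer assistance in \cite{HWY}, and for focusing heat equations in \cite{GHLL}. We use neither a force nor a computer. After a pseudoconformal transformation in case (a), both parts of the theorem concern the initial-value problem at $t=0$ for
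\begin{equation}\label{eq2}
(i\partial_t+\Delta)v=t^{-\al}N(v),\qquad \al\in[0,1).
\end{equation}
There are two ingredients.

The first is a family of radial solutions $t^{-\ga/2-i\omega}U(x/\sqrt t)$ of \eqref{eq2}. Self-similar solutions of Schr\"{o}dinger equations were studied in \cite{KaWe,CaWe}. What matters here is that the frequency $\omega$ is a free parameter. As $\omega\to\infty$ the rescaled profiles converge to a real, oscillating solution of
\begin{equation}\label{helm}
\Delta z+z=N(z),
\end{equation}
of the kind studied in \cite{MMP}. In \cite{Vi,ABC} a large parameter likewise turns the self-similar terms into a perturbation of a steady problem, at the price of a force. In our setting the steady state deforms into an exact solution.

The second ingredient is the linear instability of the standing wave $e^{-it}z$ when $z(0)$ is close to $1$. Near its first nodal sphere, which is then very large, $z$ resembles a planar dark soliton. Dark solitons are transversally unstable, as found by Kuznetsov and Turitsyn \cite{KuTu}. We express this instability through a self-adjoint Birman--Schwinger operator, in the spirit of the criterion of Rousset and Tzvetkov \cite{RoTz}. In that form a single test function detects it, so it survives the bending of the soliton. This step requires $d\geq 2$.

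Section \ref{prelim} contains the reduction to \eqref{eq2} and an unstable manifold lemma. The self-similar solutions are constructed in section \ref{selfsim}, and their instability is proved in section \ref{instab}. In section \ref{proofMain} we localize them and deduce Theorem \ref{Main1}.

\section{Preliminaries}\label{prelim}

\subsection{Notation and standard facts}
``Case (a)'' and ``case (b)'' refer to the hypotheses of the two parts of Theorem \ref{Main1}. The derivative $N'(z)$ is a real-linear map on $\C$, continuous in $z$, with $|N'(z)|\lesssim|z|^{2\sigma}$. Real Banach spaces are complexified when we speak of spectra.

We use the Strichartz estimates for pairs $(p,r)$ with $p>2$ and $2/p+d/r=d/2$, which we call admissible. For $\sigma<2/d$, equation \eqref{eq1} is globally well-posed in $L^2$, in the class of functions with locally finite Strichartz norms. Moreover, $H^1$ regularity persists and $E^1$ is conserved for $H^1$ data. See \cite{Caz} for these facts. By the local smoothing estimate \cite{CoSa} and the Aubin--Lions lemma,
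\begin{equation}\label{compact}
f\mapsto\chi W(t)f\ \text{ is compact from }L^2(\R^d)\text{ to }L^2(I\times\R^d)
\end{equation}
for $\chi\in C_0^\infty(\R^d)$ and bounded intervals $I$.

\subsection{A common form of the two problems}
Put $\al=2-d\sigma$ in case (a), $\al=0$ in case (b), and
\begin{equation*}
\ga=(1-\al)/\sigma,\qquad s=d/2-\ga.
\end{equation*}
In both cases $\al\in[0,1)$, $\ga>0$, and $s>0$. In case (b) we have $s>1$. For $\omega\in\R$ let $\mu=\ga/2+i\omega$. Equation \eqref{eq2} is invariant under
\begin{equation}\label{scaling}
v(t,x)\mapsto h^{2\mu}v(h^2t,hx),\qquad h>0.
\end{equation}

In case (a), the pseudoconformal transformation
\begin{equation*}
u(t,x)=(\mathcal{C}v)(t,x)=t^{-d/2}e^{i|x|^2/(4t)}\,\overline{v}(1/t,x/t)
\end{equation*}
takes solutions of \eqref{eq2} on $(0,T]$ to solutions of \eqref{eq1} on $[1/T,\infty)$. It preserves $L^2$ norms and admissible Strichartz norms, and
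\begin{equation}\label{pcenergy}
E^1(u(1/t))=\frac18\|(x+2it\nabla)v(t)\|_{L^2}^2+\frac{t^{d\sigma}}{q}\|v(t)\|_{L^q}^q.
\end{equation}
It takes $W(t)\phi$ to $W(t)u_+$, where, for a constant $c_d$ of modulus $(4\pi)^{-d/2}$,
\begin{equation}\label{uplus}
u_+(x)=c_d\int_{\R^d}e^{ix\cdot y/2}\,\overline{\phi}(y)\,dy,\qquad \|\nabla u_+\|_{L^2}=\frac12\|x\phi\|_{L^2}.
\end{equation}
Hence $v(t)\to\phi$ in $L^2$ as $t\to0$ if and only if $W(-t)u(t)\to u_+$ in $L^2$ as $t\to\infty$.

\subsection{Orbits on an unstable manifold}
The next lemma is a version of the Lyapunov--Perron construction. Large $n$ will correspond to small times.

\begin{lemma}\label{LP}
Let $X$ be a real Banach space and $1\leq b_0<b_1$. Let $\T=\T_0+K$, where $\|\T_0\|\leq b_0$, $K$ is compact, and $\T$ has spectral radius larger than $b_1$. For large $n$ let $G_n$ map a fixed ball around $0$ into $X$. Assume that $\|G_n(0)\|\lesssim b_1^{-n}$, and that the Lipschitz constant of $G_n-\T$ on $\{\|w\|\leq\delta\}$ tends to $0$ as $\delta+1/n\to0$.

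Then there are $b\in(b_0,b_1)$, $n_0$, and uncountably many sequences $(w_n)_{n\geq n_0}$, with distinct first terms, such that
\begin{equation}\label{orbit}
w_n=G_n(w_{n+1}),\qquad\|w_n\|\lesssim b^{-n}.
\end{equation}
Given a dense subspace of $X$, we can also find a finite-dimensional subspace $Y$ of it with the following property. For each of these sequences there are finite sequences $(w^M_n)_{n_0\leq n\leq M}$, satisfying \eqref{orbit} uniformly in $M$, with $w^M_M\in Y$ and $w^M_{n_0}\to w_{n_0}$ as $M\to\infty$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{LP}]
In $\{|z|>b_0\}$ the spectrum of $\T$ consists of isolated eigenvalues of finite multiplicity. Choose $b_0<b_-<b'<b<b_+<b_1$ so that there is no spectrum in $\{b_-\leq|z|\leq b_+\}$. Let $\Pi_u$ be the spectral projection for $\{|z|>b_+\}$ and $\Pi_s=1-\Pi_u$. The range $X_u$ of $\Pi_u$ is nontrivial and finite-dimensional, and
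\begin{equation*}
\|\T^j\Pi_s\|\lesssim b_-^j,\qquad\|\T^{-j}\Pi_u\|\lesssim b_+^{-j},\qquad j\geq0.
\end{equation*}
Approximating a basis of $X_u$ by elements of the dense subspace, we obtain $Y=\{\xi+\Lambda\xi:\xi\in X_u\}$, where $\Lambda:X_u\to\Pi_sX$ is linear and as small as we wish.

Let $\xi\in X_u$, $\|\xi\|\leq b^{-n_0}$, and $n_0<M\leq\infty$. With $f_j=G_j(w_{j+1})-\T w_{j+1}$, consider the system
\begin{equation}\label{LPsys}
w_n=\T^{n_0-n}\xi-\sum_{j=n_0}^{n-1}\T^{j-n}\Pi_uf_j+\sum_{j=n}^{M-1}\T^{j-n}\Pi_sf_j+\T^{M-n}\Lambda\Pi_uw_M,
\end{equation}
where the last term is omitted if $M=\infty$. Use the norm $\sup_nb^n\|w_n\|$. At $w=0$ the right-hand side has norm at most $C_1$, independently of $n_0$ and $M$. On the ball of radius $2C_1$ its Lipschitz constant is at most $C(\eta+\|\Lambda\|)$. Here $\eta$ bounds the Lipschitz constants of $G_j-\T$, $j\geq n_0$, on the ball of radius $2C_1b^{-n_0}$ in $X$. For $n_0$ large and $\Lambda$ small we therefore have a contraction. Its fixed point satisfies \eqref{orbit}, $\Pi_uw_{n_0}=\xi$, and $w_M\in Y$ if $M<\infty$. Different choices of $\xi$ give different first terms.

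For $n\leq M$, the solution with infinite horizon satisfies \eqref{LPsys} with the last term replaced by $\T^{M-n}\Pi_sw_M$. Both versions of this term are $O(b_-^{M-n}b^{-M})$. Subtracting, and using the weight $(b')^n$ in place of $b^n$, we get $\sup_{n\leq M}(b')^n\|w^M_n-w_n\|\lesssim(b'/b)^M\to0$.
\end{proof}

\section{Self-similar solutions}\label{selfsim}

The function $V(t,x)=t^{-\mu}U(x/\sqrt t)$ solves \eqref{eq2} if and only if
\begin{equation}\label{profile}
\Delta U-\frac i2y\cdot\nabla U-i\mu U=N(U).
\end{equation}
For $Z=e^{-i|y|^2/8}U$ this reads
\begin{equation}\label{profileZ}
\Delta Z+\Big(\frac{|y|^2}{16}+\omega+\frac{is}2\Big)Z=N(Z).
\end{equation}
Take $\omega>0$, $\ep=1/(4\omega)$, and $Z(y)=\omega^{1/(2\sigma)}z(\sqrt\omega|y|)$. Then \eqref{profileZ} becomes
\begin{equation}\label{ode}
z''+\frac{d-1}rz'+(1+\ep^2r^2+2i\ep s)z=N(z).
\end{equation}
Let $z_{A,\ep}$ be the solution with $z(0)=A$, $z'(0)=0$. It depends continuously on $(A,\ep)$ on compact intervals of existence. For $\ep=0$ we obtain a real solution $z_A=z_{A,0}$ of \eqref{helm}.

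To describe $V$ in the region $|x|^2\gg t$ we use Picard iterates in which the Laplacian is treated as a perturbation. For $\phi\in C^\infty(\R^d\setminus\{0\})$ let
\begin{equation*}
S_0=\phi,\qquad S_{l+1}(t)=\phi+i\int_0^t\big[\Delta S_l-\tau^{-\al}N(S_l)\big](\tau)\,d\tau.
\end{equation*}
Fix an integer $\nu$ with $(\nu+1)(1-\al)\geq d/2+1$ and put $S^\phi=S_\nu$. This construction is local in $x$ and commutes with \eqref{scaling}. We also write
\begin{equation*}
\mathcal{R}(v)=(i\partial_t+\Delta)v-t^{-\al}N(v).
\end{equation*}

\begin{proposition}\label{Prof}
Fix $A\in(0,1)$.

(i) For small $\ep\geq0$ the function $z_{A,\ep}$ is defined on $[0,\infty)$ and decays at least like a negative power of $r$. As $\ep\to0$ it converges uniformly to $z_A$.

(ii) For small $\ep>0$ there is $c\neq0$ such that, with $\phi_0=c|x|^{-2\mu}$ and $S=S^{\phi_0}$, the remainder $R=V-S$ satisfies
\begin{equation}\label{Rbound}
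|\nabla^jR(t,x)|\lesssim t^{s-j}|x|^{j+\ga-d}\qquad\text{ if }|x|^2\geq Ct.
\end{equation}
Moreover,
\begin{equation}\label{Ubound}
|\nabla^jU(y)|\lesssim\langle y\rangle^{-\ga-j}+\langle y\rangle^{j+\ga-d}.
\end{equation}
These bounds hold for $j=0,1$ in case (a) and for all $j$ in case (b), with constants that may depend on $\ep$.
\end{proposition}

The proof uses two lemmas. The point of the first is its uniformity in $\ep$.

\begin{lemma}\label{decay}
There are $\delta_0,c_0,C>0$ such that the following holds for all $\ep\in[0,1]$ and $r_1\geq1$. If $z$ solves \eqref{ode} near $r_1$ and $\delta:=|z(r_1)|+|z'(r_1)|\leq\delta_0$, then $z$ extends to $[r_1,\infty)$ and $|z(r)|\leq C\delta(r/r_1)^{-c_0}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{decay}]
Let $\Omega=1+\ep^2r^2$, $g=r^{(d-1)/2}\Omega^{1/4}$, $\zeta=gz$, and let a dot denote $\Omega^{-1/2}\partial_r$. Then
\begin{equation*}
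\ddot\zeta+\zeta=\Big(\frac{\ddot g}g-\frac{2i\ep s}\Omega\Big)\zeta+\kappa N(\zeta),\qquad\kappa=\frac{g^{-2\sigma}}{\Omega}.
\end{equation*}
We have $|\ddot g/g|\lesssim\Omega^{-1}r^{-2}$ and $|\kappa'/\kappa|\lesssim r^{-1}$, uniformly in $\ep$. Let
\begin{equation*}
\mathcal{H}=|\dot\zeta|^2+|\zeta|^2-\frac{\kappa}{\sigma+1}|\zeta|^q.
\end{equation*}
Suppose that $|z|^{2\sigma}\leq\eta\leq1/2$ on $[r_1,r_2]$. There $\kappa|\zeta|^{2\sigma}\leq\eta$, so $\mathcal{H}\geq(1-\eta)(|\dot\zeta|^2+|\zeta|^2)$. With $\xi=\ep r\Omega^{-1/2}\in[0,1]$, the equation gives
\begin{equation*}
\mathcal{H}'\leq\Big(\frac C{r^2}+\frac{2s\xi+C\eta}r\Big)\mathcal{H},\qquad\text{ while }\qquad(g^2)'=\frac{d-1+\xi^2}rg^2.
\end{equation*}
Since $2s=d-2\ga$ and $d\geq 2$, there is $c_0>0$ such that
\begin{equation*}
d-1+\xi^2-2s\xi=2\ga\xi+(1-\xi)(d-1-\xi)\geq4c_0\quad\text{ for }\xi\in[0,1].
\end{equation*}
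Fix $\eta$ with $C\eta\leq2c_0$. Then $|z|^2\lesssim\mathcal{H}/g^2\lesssim\delta^2(r/r_1)^{-2c_0}$ on $[r_1,r_2]$. If $\delta_0$ is small this improves the assumption on $z$, and the lemma follows by continuity.
\end{proof}

\begin{lemma}\label{outer}
Assume that $|\nabla^j\phi|\lesssim_j\varpi|x|^{-j}$ for all $j$, where $0<\varpi(x)\lesssim|x|^{-\ga}$. Assume also that $\varpi=|\phi|$ or that $\sigma$ is an integer. Then, for $|x|^2\geq Ct$ and all $j$,
\begin{equation}\label{Sbound}
|\nabla^j(S^\phi-\phi)|\lesssim\varpi|x|^{-j}\Big(\frac t{|x|^2}\Big)^{1-\al},\qquad|\nabla^j\mathcal{R}(S^\phi)|\lesssim t^{d/2}|x|^{-\ga-d-2-j}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{outer}]
Let $\vartheta=(t/|x|^2)^{1-\al}$, so that $t/|x|^2\leq\vartheta$ and $t^{1-\al}\varpi^{2\sigma}\lesssim\vartheta$. We claim that $D_l=S_{l+1}-S_l$ satisfies
\begin{equation}\label{Dl}
|\nabla^jD_l|+t|\nabla^j\partial_tD_l|\lesssim\varpi|x|^{-j}\vartheta^{l+1},\qquad 0\leq l\leq\nu.
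\end{equation}
For $l=0$ this is clear. If it holds below $l$, then
\begin{equation*}
|\nabla^j[N(S_l)-N(S_{l-1})]|\lesssim\varpi^{2\sigma+1}|x|^{-j}\vartheta^l.
\end{equation*}
For polynomial $N$ this is the Leibniz rule. If $\varpi=|\phi|$, write $N(S_l)=N(\phi)N(S_l/\phi)$. For $C$ large, the quotients $S_l/\phi$ and $S_{l-1}/\phi$ lie within $1/2$ of $1$, where $N$ is smooth, and the same bound follows. Now \eqref{Dl} follows from
\begin{equation*}
\partial_tD_l=i\Delta D_{l-1}-it^{-\al}[N(S_l)-N(S_{l-1})].
\end{equation*}
Since $\mathcal{R}(S_\nu)=-i\partial_tD_\nu$, we obtain \eqref{Sbound}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prof}]
(i) The function $\frac12(z_A')^2+\frac12z_A^2-\frac1q|z_A|^q$ has derivative $-(d-1)(z_A')^2/r$. It follows that $z_A$ is global, that $|z_A|\leq A$ and $|z_A'|\leq1$, and that $\int_1^\infty(z_A')^2\,dr/r<\infty$. So $\int_{r_n}^{r_n+1}(z_A')^2\,dr\to0$ for some $r_n\to\infty$. A subsequence of $z_A(r_n+\cdot)$ converges in $C^1[0,1]$ to a constant solution of $z''+z=N(z)$ of modulus at most $A<1$, that is, to $0$. Therefore $|z_A(r_1)|+|z_A'(r_1)|<\delta_0$ for some $r_1\geq1$. By continuity, Lemma \ref{decay} applies at $r_1$ to $z_{A,\ep}$ for all small $\ep$. The uniform decay and the convergence on compact intervals give (i).

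(ii) Write the radial form of \eqref{profile} as $\mathcal{P}U=N(U)$. The equation $\mathcal{P}f=0$ is Kummer's equation in the variable $ir^2/4$. It has solutions
\begin{equation*}
\Phi_1=r^{-2\mu}(1+O(r^{-2})),\qquad\Phi_2=e^{ir^2/4}r^{2\mu-d}(1+O(r^{-2})),
\end{equation*}
whose expansions can be differentiated \cite[Chapter 7]{Ol}. Their Wronskian is $\frac i2e^{ir^2/4}r^{1-d}$. For any $f$ define $c_1(r),c_2(r)$ by $f=c_1\Phi_1+c_2\Phi_2$ and $f'=c_1\Phi_1'+c_2\Phi_2'$. Then, for large $r$,
\begin{equation}\label{varconst}
|c_1'|\lesssim r^{\ga-1}|\mathcal{P}f|,\qquad|c_2'|\lesssim r^{d-\ga-1}|\mathcal{P}f|.
\end{equation}

Take first $f=U$, and let $y=|c_1|+r^{-2s}|c_2|$, so that $|U|\lesssim r^{-\ga}y$. By (i), $|\mathcal{P}U|\lesssim r^{-2\sigma c_0}|U|$. Thus $y'\leq Cr^{-1-2\sigma c_0}y$, and $y$ is bounded. Hence $|U|\lesssim r^{-\ga}$, and $c_1(r)$ has a limit $c$ at infinity.

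Let $S=S^{\phi_0}$ for this value of $c$, with $S=0$ if $c=0$. By scaling, $S(t,x)=t^{-\mu}U_*(|x|/\sqrt t)$. By Lemma \ref{outer}, the coefficient $c_1$ of $U_*$ also tends to $c$. Take now $f=U-U_*$. Its coefficient $c_1$ tends to $0$, and
\begin{equation*}
|f|\lesssim r^{-\ga},\qquad|\mathcal{P}f|\lesssim r^{-2(1-\al)}|f|+r^{-\ga-d-2}.
\end{equation*}
Suppose that $|f|\lesssim r^{-\beta}$ for some $\beta\in[\ga,d-\ga]$. Integrate the first bound in \eqref{varconst} from infinity and the second from a fixed point. This gives
\begin{equation*}
|c_1|\lesssim r^{\ga-\beta-2(1-\al)},\qquad|c_2|\lesssim1+r^{d-\ga-\beta-(1-\al)}.
\end{equation*}
So $\beta$ can be replaced by $\min(\beta+1-\al,d-\ga)$. After finitely many steps we reach $\beta=d-\ga$, and then $|f|\lesssim r^{\ga-d}$ and $|f'|\lesssim r^{1+\ga-d}$. In case (b), $U$ is smooth, and differentiating the equation for $f$ gives $|f^{(j)}|\lesssim r^{j+\ga-d}$ by induction. This proves \eqref{Rbound} and \eqref{Ubound}.

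It remains to show that $c\neq0$. From \eqref{profileZ},
\begin{equation*}
r^{d-1}\Im(\overline ZZ')(r)=-\frac s2\int_0^r|Z(\varrho)|^2\varrho^{d-1}\,d\varrho.
\end{equation*}
If $c=0$ then $U=f$, and the left-hand side is $O(r^{-2s})$. This forces $Z\equiv0$, which is false.
\end{proof}

\section{An instability theorem}\label{instab}

Consider the linearization of \eqref{eq2} at $V$,
\begin{equation}\label{lin}
(i\partial_t+\Delta)w=t^{-\al}N'(V)w,\qquad t\in[1,4],\qquad w(1)=f.
\end{equation}
Let $Df(y)=4^\mu f(2y)$, and define
\begin{equation*}
\T f=D(w(4)),\qquad\T_0=DW(3).
\end{equation*}
Thus $\T$ is the linearized flow over one period of the scaling.

In case (a) let $k=m=0$. In case (b) let $m=\lfloor s\rfloor+1$ and fix $k\in(s,m)$. In both cases put $X=H^k$, normed by $(\|f\|_{L^2}^2+\|f\|_{\dot H^k}^2)^{1/2}$. Since $D$ multiplies the $\dot H^j$ norm by $2^{j-s}$,
\begin{equation}\label{T0}
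\|\T_0\|_{X\to X}\leq2^{k-s}.
\end{equation}
We have $m+\ga-d<0$ in both cases. By \eqref{Ubound}, the derivatives of $V$ of order at most $m$ are therefore bounded and tend to $0$ at spatial infinity, uniformly for $t\in[1,4]$. In particular $\T$ is bounded on $L^2$, $H^m$, and $X$.

\begin{proposition}\label{Unst}
There are $A\in(0,1)$ and $\ep>0$, as in Proposition \ref{Prof}, such that $\T-\T_0$ is compact on $X$ and the spectral radius of $\T$ on $X$ exceeds $2^{s+1}$.
\end{proposition}

The heart of the matter is the limit $\ep=0$. Regard $z_A$ as a radial function on $\R^d$, and set
\begin{equation*}
L_-=-\Delta-1+|z_A|^{2\sigma},\qquad P=2\sigma|z_A|^{2\sigma},\qquad L_+=L_-+P.
\end{equation*}

\begin{lemma}\label{snake}
If $A$ is sufficiently close to $1$, there are $\lambda>0$ and real functions $w_1,w_2\in H^2(\R^d)$, $w_1\neq0$, with
\begin{equation}\label{eigen}
L_-w_2=\lambda w_1,\qquad-L_+w_1=\lambda w_2.
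\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{snake}]
For $\lambda>0$ let
\begin{equation*}
F_\lambda(x)=\frac x{x^2+\lambda^2},\qquad B(\lambda)=P^{1/2}F_\lambda(L_-)P^{1/2}.
\end{equation*}
Since $P$ and $F_\lambda$ vanish at infinity, $B(\lambda)$ is a compact self-adjoint operator on real $L^2$. It is norm continuous in $\lambda$ and tends to $0$ as $\lambda\to\infty$. We claim that, for $A$ close to $1$, there are $\lambda_0>0$ and $f\in L^2$ with
\begin{equation}\label{test}
\langle B(\lambda_0)f,f\rangle<-\|f\|_{L^2}^2.
\end{equation}

Assume this for the moment. By continuity, the bottom of the spectrum of $B(\lambda)$ equals $-1$ for some $\lambda>\lambda_0$. So $B(\lambda)f_0=-f_0$ for some $f_0\neq0$. Put $g=P^{1/2}f_0$ and
\begin{equation*}
w_1=-L_-(L_-^2+\lambda^2)^{-1}g,\qquad w_2=-\lambda(L_-^2+\lambda^2)^{-1}g.
\end{equation*}
Then $P^{1/2}w_1=f_0\neq0$ and $Pw_1=g$. Clearly $L_-w_2=\lambda w_1$, and $-L_+w_1=-L_-w_1-g=\lambda w_2$. It remains to prove \eqref{test}.

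Let $r_A$ be the first point at which $z_A=1/2$. Since $z_1\equiv1$, we have $r_A\to\infty$ as $A\to1$. Along any sequence $A\to1$, a subsequence of $z_A(r_A+\cdot)$ converges locally uniformly to a solution of
\begin{equation*}
\Theta''+\Theta=N(\Theta),\qquad\Theta(0)=1/2,\qquad 1/2\leq\Theta\leq1\ \text{ on }(-\infty,0].
\end{equation*}
Such a solution is concave and bounded on $(-\infty,0]$, so $\Theta(-\infty)=1$. Hence $\Theta$ is the unique decreasing heteroclinic solution from $1$ to $-1$ with $\Theta(0)=1/2$, and the whole family converges. This solution is the dark soliton. Its derivative decays exponentially.

Let $\ell=-\partial_{x_1}^2-1+|\Theta|^{2\sigma}$ on $L^2(\R)$ and $P_\infty=2\sigma|\Theta|^{2\sigma}$. The essential spectrum of $\ell$ is $[0,\infty)$. Differentiating the equation for $\Theta$ gives $(\ell+P_\infty)\Theta'=0$, so $\langle\ell\Theta',\Theta'\rangle<0$. Thus $\ell$ has a simple lowest eigenvalue $-E<0$, with a real normalized eigenfunction $\psi$. Let $\delta>0$ be its distance to the rest of the spectrum, and let $p_0=\langle P_\infty\psi,\psi\rangle>0$.

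For $0<\lambda_0<\min(E,\delta/2)$, the operator $\ell+E-\lambda_0$ equals $-\lambda_0$ on $\psi$ and is at least $\delta/2$ on the orthogonal complement. Therefore
\begin{equation*}
\langle F_{\lambda_0}(\ell+E-\lambda_0)P_\infty\psi,P_\infty\psi\rangle\leq-\frac{p_0^2}{2\lambda_0}+\frac2\delta\|P_\infty\psi\|_{L^2}^2.
\end{equation*}
Fix $\lambda_0$ so small that the right-hand side is less than $-2p_0$. Write $x=(x_1,x')$ with $x'\in\R^{d-1}$; here we use $d\geq 2$. Choose a real function $\eta(x')$ with $\|\eta\|_{L^2}=1$ whose Fourier transform is supported sufficiently near the sphere $|\xi'|^2=E-\lambda_0$. Let $f=P_\infty^{1/2}\psi(x_1)\eta(x')$. By Plancherel's theorem in $x'$,
\begin{equation}\label{testlimit}
\langle F_{\lambda_0}(\ell-\Delta_{x'})P_\infty^{1/2}f,P_\infty^{1/2}f\rangle<-p_0=-\|f\|_{L^2}^2.
\end{equation}

Now move the origin to the point $r_Ae_1$. The functions $z_A(|x+r_Ae_1|)$ are bounded by $1$ and converge pointwise to $\Theta(x_1)$. So the translates of $L_-$ converge to $\ell-\Delta_{x'}$ in the strong resolvent sense, and the translates of $P^{1/2}$ converge strongly to $P_\infty^{1/2}$ as operators. Since $F_{\lambda_0}$ is bounded and continuous, \eqref{testlimit} implies \eqref{test} for $f(\cdot-r_Ae_1)$ when $A$ is close to $1$.
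\end{proof}

\begin{proof}[Proof of Proposition \ref{Unst}]
Fix $A$ and $\lambda$ as in Lemma \ref{snake}.

We begin with compactness, which holds for every small $\ep>0$. By Duhamel's formula,
\begin{equation*}
(\T-\T_0)f=-iD\int_1^4W(4-t)\big[t^{-\al}N'(V)w(t)\big]\,dt.
\end{equation*}
If a factor $\chi\in C_0^\infty$ is inserted in front of $N'(V)$, this operator is compact on $L^2$, by the adjoint of \eqref{compact}. Since $N'(V)$ vanishes at spatial infinity, $\T-\T_0$ is a norm limit of such operators, hence compact on $L^2$. In case (b) it is also bounded on $H^m$, so it is compact on $H^k$ by interpolation.

Next, substitute $w(t,x)=t^{-\mu}e^{i|y|^2/8}\widetilde w(\log t,\sqrt\omega y)$, $y=x/\sqrt t$, in \eqref{lin}. Identify $\C$ with $\R^2$, and let $J$ be the matrix of multiplication by $-i$. The computation that led to \eqref{ode} gives
\begin{equation*}
\partial_\tau\widetilde w=(\omega\mathcal{L}_\ep-s/2)\widetilde w,\qquad\mathcal{L}_\ep=JH_\ep+Q_\ep,
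\end{equation*}
where
\begin{equation*}
H_\ep=-\Delta-1-\ep^2|y|^2,\qquad Q_\ep=JN'(z_{A,\ep}).
\end{equation*}
The operator $H_\ep$ is essentially self-adjoint on $C_0^\infty$ \cite[Section X.5]{RS}, so $JH_\ep$ is skew-adjoint. On $L^2$, the operator $\T$ is conjugate to $4^{\omega\mathcal{L}_\ep-s/2}$. By Proposition \ref{Prof} (i), the matrices $Q_\ep$ vanish at infinity and converge uniformly to $Q_0$. Also, \eqref{eigen} says exactly that $\lambda$ is an eigenvalue of $\mathcal{L}_0$.

For $\Re\zeta>0$ let $K_\ep(\zeta)=Q_\ep(\zeta-JH_\ep)^{-1}$. This is an analytic family of operators, and they are compact by local elliptic regularity and Rellich's theorem. The number $\zeta$ is an eigenvalue of $\mathcal{L}_\ep$ if and only if $1-K_\ep(\zeta)$ is not invertible. We claim that
\begin{equation}\label{normconv}
\|K_\ep(\zeta)-K_0(\zeta)\|\to0\ \text{ as }\ep\to0,\text{ locally uniformly in }\zeta.
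\end{equation}
Indeed, let $\ep_n\to0$, let $\zeta_n\to\zeta$ with $\Re\zeta>0$, and let $f_n\rightharpoonup f$ in $L^2$. The functions $g_n=(\zeta_n-JH_{\ep_n})^{-1}f_n$ are bounded in $L^2$ and in $H^2_{\mathrm{loc}}$. Any weak limit $g$ solves $(\zeta-JH_0)g=f$. Hence $g_n\to(\zeta-JH_0)^{-1}f$ in $L^2_{\mathrm{loc}}$, and $K_{\ep_n}(\zeta_n)f_n\to K_0(\zeta)f$ in $L^2$. By compactness, $K_0(\zeta_n)f_n$ has the same limit. This proves \eqref{normconv}.

The operator $1-K_0(\zeta)$ is invertible for large $\Re\zeta$. By the analytic Fredholm theorem, it is invertible on the boundary of some disc centered at $\lambda$ of radius less than $\lambda/2$. Suppose that $\mathcal{L}_\ep$ had no eigenvalue in this disc, for a sequence $\ep\to0$. By \eqref{normconv} and the maximum principle, $(1-K_\ep(\lambda))^{-1}$ would be uniformly bounded. Then $1-K_0(\lambda)$ would be invertible, which it is not.

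Thus, for all small $\ep$, the operator $\T$ has an eigenvalue on $L^2$ of modulus at least $4^{\omega\lambda/2-s/2}$. Since $\omega=1/(4\ep)$, this exceeds $2^{s+1}$ when $\ep$ is small. The eigenvalue lies outside the essential spectrum, so it is also an eigenvalue of the adjoint. The corresponding eigenfunctional restricts to a nonzero functional on the dense subspace $X$. Hence the eigenvalue belongs to the spectrum of $\T$ on $X$.
\end{proof}

\section{Proof of the main theorem}\label{proofMain}

We fix $A$ and $\ep$ as in Proposition \ref{Unst}, and with them $\omega$, $V$, $c$, $\phi_0$, $S$, and $R$.

\subsection{The data and an approximate solution}
We consider functions $\phi\in C^\infty(\R^d\setminus\{0\})$ that equal $\phi_0=c|x|^{-2\mu}$ for $0<|x|\leq r_0$, for some $r_0>0$, and satisfy one further condition.
\begin{itemize}
\item In case (a), $\phi$ has no zeros and is a constant multiple of $|x|^{-d-2}$ for large $|x|$.
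\item In case (b), $\phi$ has compact support.
\end{itemize}

In case (a) these functions are dense in $L^2(\langle x\rangle^2dx)$. Indeed, any element of this space can be approximated by $\varrho e^{i\theta}$ with $\varrho\geq0$, $\theta$ real, and $\varrho,\theta\in C_0^\infty(\R^d\setminus\{0\})$. Since $\ga<d/2$, we can add to $\varrho$ a positive function of small norm with the required behavior at $0$ and at infinity. Then we adjust $\theta$ near $0$. So the corresponding states \eqref{uplus} form a dense subset $\mathcal{A}$ of $H^1$.

In case (b) we have $2(\ga+1)<d$ and $\ga q<d$, so $\phi_0$ belongs locally to $\mathcal{E}$. Its smooth truncations to $|x|\lesssim r_0$ tend to $0$ in $\mathcal{E}$ as $r_0\to0$. Since $C_0^\infty(\R^d\setminus\{0\})$ is dense in $\mathcal{E}$, our functions form a dense subset $\mathcal{B}$ of $\mathcal{E}$.

Fix such a $\phi$. Lemma \ref{outer} applies, with $\varpi=|\phi|$ in case (a) and $\varpi=|x|^{-\ga}$ in case (b). In case (a) let $\chi\in C_0^\infty(\R^d)$ equal $1$ for $|x|\leq r_0$. In case (b) let $\chi\equiv1$. For small $t>0$ define
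\begin{equation*}
v_*=\begin{cases}V&\text{ if }|x|\leq r_0;\\ S^\phi+\chi R&\text{ if }|x|\geq r_0/2.\end{cases}
\end{equation*}
The two formulas agree on the overlap, because $S^\phi=S$ there. The error $e=\mathcal{R}(v_*)$ vanishes for $|x|<r_0$. For $|x|\geq r_0$,
\begin{equation*}
\begin{split}
e={}&\mathcal{R}(S^\phi)-\chi\mathcal{R}(S)+2\nabla\chi\cdot\nabla R+R\Delta\chi\\
&+t^{-\al}\chi\big[N(S+R)-N(S)\big]-t^{-\al}\big[N(S^\phi+\chi R)-N(S^\phi)\big].
\end{split}
\end{equation*}

We estimate $e$ using \eqref{Rbound} and \eqref{Sbound}. The first two terms are $O(t^{d/2})$ in $H^m$. In case (a) the remaining terms are supported in a fixed ball and are $O(t^{s-1})$. In case (b) the terms with derivatives of $\chi$ vanish. Each bracket is then a sum of monomials of degree $2\sigma+1$ with at least one factor $R$ or $\overline R$. The other factors are $O(|x|^{-\ga})$, and each derivative costs at most $C|x|/t$. Since $2\sigma\ga=2$, the derivatives of order $j$ of the brackets are $O(t^{s-j}|x|^{j+\ga-d-2})$. This is square integrable on $|x|\geq r_0$ for $j\leq m\leq s+1$. Thus
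\begin{equation}\label{err}
\begin{split}
&\|e(t)\|_{L^2}\lesssim t^{s-1}\qquad\text{ in case (a)};\\
&\|\nabla^je(t)\|_{L^2}\lesssim t^{s-j},\quad 0\leq j\leq m,\qquad\text{ in case (b)}.
\end{split}
\end{equation}

\subsection{Exact solutions}
For $h=2^{-n-1}$ and $t\in[1,4]$ let
\begin{equation*}
v_n(t,y)=h^{2\mu}v_*(h^2t,hy),\qquad e_n(t,y)=h^{2\mu+2}e(h^2t,hy).
\end{equation*}
The difference $v_n-V$ is supported in $|y|\geq r_0/h$, and by \eqref{Rbound} and \eqref{Sbound},
\begin{equation}\label{vnV}
\sup_{t\in[1,4]}\|v_n(t)-V(t)\|_{W^{m,\infty}}\to0\quad\text{ as }n\to\infty.
\end{equation}
Also $\|\nabla^je_n(t)\|_{L^2}=h^{2+j-s}\|\nabla^je(h^2t)\|_{L^2}$. Let
\begin{equation*}
(b_0,b_1)=(1,2^s)\ \text{ in case (a)},\qquad(b_0,b_1)=(2^{k-s},2)\ \text{ in case (b)}.
\end{equation*}
Then $1\leq b_0<b_1<2^{s+1}$, and \eqref{err} gives
\begin{equation}\label{en}
\|e_n\|_{L^1([1,4]:X)}\lesssim b_1^{-n}.
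\end{equation}

The function $v_n+w$ solves \eqref{eq2} on $[1,4]$ if and only if
\begin{equation}\label{weq}
\begin{split}
&(i\partial_t+\Delta)w-t^{-\al}N'(V)w=t^{-\al}\mathcal{M}_n(w)-e_n,\\
&\mathcal{M}_n(w)=N(v_n+w)-N(v_n)-N'(V)w.
\end{split}
\end{equation}
We solve this equation in a space $\mathcal{S}$, placing the right-hand side in a space $\mathcal{N}$. In case (a), let $(p,q)$ be admissible, so that $p>q$, and take
\begin{equation*}
\mathcal{S}=C_tL^2\cap L^p_tL^q,\qquad\mathcal{N}=L^1_tL^2+L^{p'}_tL^{q'}.
\end{equation*}
In case (b), choose $p>2\sigma$ with $k>d/2-2/p$, which is possible since $k>s$, and take
\begin{equation*}
\mathcal{S}=C_tH^k\cap L^p_tL^\infty,\qquad\mathcal{N}=L^1_tH^k.
\end{equation*}
Multiplication by functions in $W^{m,\infty}$ is bounded on $X$. So the Strichartz estimates, with Sobolev embedding in case (b), show that the linear problem \eqref{lin} with a forcing term $g$ satisfies $\|w\|_{\mathcal{S}}\lesssim\|w(1)\|_X+\|g\|_{\mathcal{N}}$. We claim that
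\begin{equation}\label{lip}
\|\mathcal{M}_n(w)-\mathcal{M}_n(\widetilde w)\|_{\mathcal{N}}\leq o(1)\|w-\widetilde w\|_{\mathcal{S}}\quad\text{ as }\ \frac1n+\|w\|_{\mathcal{S}}+\|\widetilde w\|_{\mathcal{S}}\to0.
\end{equation}

In case (a), since $V$ is bounded, for every $\eta>0$ we have
\begin{equation*}
|\mathcal{M}_n(w)-\mathcal{M}_n(\widetilde w)|\leq\big[\eta+C_\eta(|v_n-V|^{2\sigma}+|w|^{2\sigma}+|\widetilde w|^{2\sigma})\big]|w-\widetilde w|.
\end{equation*}
Then \eqref{lip} follows from \eqref{vnV} and H\"older's inequality, because $p>q$. In case (b), $\mathcal{M}_n(w)$ is the sum of $(N'(v_n)-N'(V))w$ and of monomials in $(w,\overline w)$ of degrees between $2$ and $2\sigma+1$, with coefficients bounded in $W^{m,\infty}$. Then \eqref{lip} follows from \eqref{vnV}, the inequality
\begin{equation*}
\|fg\|_{H^k}\lesssim\|f\|_{H^k}\|g\|_{L^\infty}+\|f\|_{L^\infty}\|g\|_{H^k},
\end{equation*}
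and H\"older's inequality in time, because $p>2\sigma$.

By the contraction principle, for $n$ large and $f$ small in $X$, equation \eqref{weq} has a solution with $w(1)=f$ and $\|w\|_{\mathcal{S}}\lesssim\|f\|_X+b_1^{-n}$. Put $G_n(f)=D(w(4))$. By \eqref{T0}, Proposition \ref{Unst}, \eqref{en}, and \eqref{lip}, the hypotheses of Lemma \ref{LP} hold. We apply it with the dense subspace $C_0^\infty(\R^d)$.

Each sequence $(w_n)$ given by the lemma determines, after undoing the scaling, a solution $v=v_*+w$ of \eqref{eq2} on $(0,T]$, where $T=4^{-n_0}$. Here
\begin{equation*}
w(4^{-n},x)=4^{n\mu}w_n(2^nx),
\end{equation*}
and the relation $w_n=G_n(w_{n+1})$ says that the pieces on consecutive intervals match. These solutions have distinct values at $t=T$. On $[4^{-n-1},4^{-n}]$ we have
\begin{equation*}
\|w(t)\|_{L^2}\lesssim2^{-ns}b^{-n},\qquad\|w(t)\|_{\dot H^k}\lesssim2^{n(k-s)}b^{-n}.
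\end{equation*}
Since $b>b_0$, it follows that
\begin{equation}\label{wzero}
\lim_{t\to0}\|w(t)\|_{H^k}=0.
\end{equation}

\subsection{Proof of part (a)}
We first check that
\begin{equation}\label{vstar}
v_*(t)\to\phi\quad\text{ and }\quad(x+2it\nabla)v_*(t)\to x\phi\qquad\text{ in }L^2\text{ as }t\to0.
\end{equation}
Both limits hold pointwise for $x\neq0$, by \eqref{Rbound} and \eqref{Sbound}. On a ball containing the support of $\chi$, \eqref{Ubound} gives
\begin{equation*}
|v_*|\lesssim(\sqrt t+|x|)^{-\ga},\qquad t|\nabla v_*|\lesssim(\sqrt t+|x|)^{1-\ga}\lesssim|x|^{-\ga}.
\end{equation*}
Outside this ball, $|v_*|+|\nabla v_*|\lesssim|x|^{-d-2}$. So \eqref{vstar} follows by dominated convergence.

Let $v$ be one of the solutions constructed above. Then $u=\mathcal{C}v$ solves \eqref{eq1} on $[1/T,\infty)$ and extends to a global $L^2$ solution. By \eqref{wzero} and \eqref{vstar},
\begin{equation}\label{L2scat}
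W(-t)u(t)\to u_+\quad\text{ in }L^2\text{ as }t\to\infty,
\end{equation}
where $u_+$ is given by \eqref{uplus}. It remains to pass from $L^2$ to $H^1$, and for this we use the finite sequences in Lemma \ref{LP}.

They give solutions $v^M$ of \eqref{eq2} on $[t_M,T]$, $t_M=4^{-M}$, with $v^M(T)\to v(T)$ in $L^2$ and
\begin{equation*}
v^M(t_M,x)=v_*(t_M,x)+4^{M\mu}w^M_M(2^Mx).
\end{equation*}
The functions $w^M_M$ form a bounded set in a finite-dimensional subspace of $C_0^\infty$. So applying $x+2it_M\nabla$ to the last term gives a function of $L^2$ norm $O(2^{-M(1+s)})$. Also $\|v^M(t_M)\|_{L^\infty}\lesssim t_M^{-\ga/2}$ and $\|v^M(t_M)\|_{L^2}\lesssim1$, whence
\begin{equation*}
t_M^{d\sigma}\|v^M(t_M)\|_{L^q}^q\lesssim t_M^{d\sigma-\ga\sigma}=t_M.
\end{equation*}
By \eqref{pcenergy}, \eqref{vstar}, and \eqref{uplus}, the functions $u^M=\mathcal{C}v^M$ are $H^1$ solutions of \eqref{eq1}, and their conserved energies converge to $\frac12\|\nabla u_+\|_{L^2}^2$.

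Since $u^M(1/T)\to u(1/T)$ in $L^2$, lower semicontinuity shows that $u(1/T)\in H^1$ and $E^1(u(1/T))\leq\frac12\|\nabla u_+\|_{L^2}^2$. Hence $u\in C(\R:H^1)$, and conservation of energy gives
\begin{equation*}
\|\nabla W(-t)u(t)\|_{L^2}\leq\|\nabla u_+\|_{L^2}\quad\text{ for all }t.
\end{equation*}
Together with \eqref{L2scat}, this implies convergence in $H^1$. We have obtained uncountably many solutions satisfying \eqref{scat} with the same $u_+$, which proves part (a).

\subsection{Proof of part (b)}
Here \eqref{eq2} is \eqref{eq1}, and we take $u=v$. Since $k>s>1$ and $q<d\sigma$, we have $H^k\hookrightarrow\mathcal{E}$. So $w$ extends to an element of $C([0,T]:\mathcal{E})$ with $w(0)=0$, by \eqref{wzero}.

Since $s>1$, \eqref{Ubound} gives $|V|\lesssim|x|^{-\ga}$ and $|\nabla V|\lesssim|x|^{-\ga-1}$, uniformly in $t$. These bounds are locally in $L^q$ and $L^2$, respectively. For $|x|\geq r_0$, the function $S^\phi$ is supported in a fixed ball and converges smoothly to $\phi$, while
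\begin{equation*}
|R|+|\nabla R|\lesssim t^{s-1}|x|^{-d/2-(s-1)}.
\end{equation*}
By dominated convergence, $v_*\in C([0,T]:\mathcal{E})$ and $v_*(0)=\phi$. Hence $u\in C([0,T]:\mathcal{E})$, $u(0)=\phi$, and \eqref{eq1} holds in $C([0,T]:H^{-1}+L^{q'})$.

Finally we verify the conservation laws. On a compact interval $I\subset(0,T]$ we have $u\in L^p_tL^\infty$ with $p>2\sigma$. Since
\begin{equation*}
\|N(u)\|_{H^1}\lesssim\|u\|_{L^\infty}^{2\sigma}\|u\|_{H^1},\qquad\|N(u)\|_{L^2}^2\leq\|u\|_{L^\infty}^{2\sigma}\|u\|_{L^q}^q,
\end{equation*}
it follows that $N(u)\in L^1_tH^1\cap L^2_tL^2$ on $I$. In particular $E^0$ is constant on $I$. Let $u_\delta=e^{\delta\Delta}u$ and $N_\delta=e^{\delta\Delta}N(u)$. Then
\begin{equation*}
\frac d{dt}E^1(u_\delta)=\Re\big\langle N(u_\delta)-N_\delta,\,i(\Delta u_\delta-N_\delta)\big\rangle.
\end{equation*}
By dominated convergence, $N(u_\delta)-N_\delta\to0$ in $L^1_tH^1\cap L^2_tL^2$ as $\delta\to0$. Meanwhile $\Delta u_\delta$ is bounded in $L^\infty_tH^{-1}$ and $N_\delta$ is bounded in $L^2_tL^2$. So $E^1(u)$ is constant on $I$. By continuity at $t=0$, both quantities are constant on $[0,T]$. This proves part (b) and completes the proof of Theorem \ref{Main1}.

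\end{document}
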